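# Gal's conjecture for hyperplane arrangements and τ-tilting finite algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gal's γ-positivity conjecture for all simplicial hyperplane arrangements and for the g-fans of all τ-tilting finite algebras. Both results follow from one theorem: the toric h-polynomial of a complete fan is γ-positive if the fan is built by refinements whose fibres have dimension at most one. This also covers all non-simplicial arrangements, all lattice quotients of finite weak orders, and all triangle-free hypergraphic polytopes. We then determine exactly when the core label order of a finite lattice of torsion classes satisfies Chapoton's identity between the F-triangle and the M-triangle. The identity conjectured by Garver and McConville for nonkissing complexes fails, already for rectangles.

## 1. Introduction

The h-polynomial of a simplicial sphere of dimension $r-1$ can be written uniquely as

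$$h(q)=\sum_i\gamma_i\,q^i(1+q)^{r-2i}. \tag{1}$$

Put $\gamma(z)=\sum_i\gamma_iz^i$. Inequalities between polynomials are always meant coefficientwise. Gal [Ga] conjectured that $\gamma\ge0$ for every flag sphere. For even $r$, the inequality $\gamma_{r/2}\ge0$ is the Charney–Davis conjecture.

Our starting point is Mühle's comparison of the freehedron with the cube and the associahedron [Mü]. The graph of each polytope is the diagram of a lattice built by interval doublings. The core label order of that lattice has two notable properties.

- Its rank polynomial is the h-polynomial of the polytope, and is γ-positive. For the freehedron it is $(1+q)^n+(n-1)q(1+q)^{n-2}$.
- Its Möbius function is tied to the face numbers by Chapoton's identity.

The main general sources of such pairs of a polytope and a lattice are simplicial arrangements and τ-tilting finite algebras. Both give flag spheres. We show that γ-positivity holds for all of them, and we characterize the algebras that satisfy Chapoton's identity.

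### Previous results

Gal's conjecture is known in the following principal cases:

- spheres of dimension at most four [DO, Ga];
- barycentric subdivisions of regular cell decompositions of spheres [Ka2];
- flag nestohedra and, more generally, iterated edge subdivisions of the cross-polytope [Vo];
- Coxeter complexes, case by case [Ste].

Leung and Reiner [LR] treated the Charney–Davis inequality for locally convex normal fans of rational simple polytopes. Matroid analogues of Gal's conjecture are proved in [CFL].

Degen, Henetmayr, Mišinová, Pielasa and Rieg [DHMPR] extended the Coxeter case to restrictions of reflection arrangements, and asked which simplicial arrangements are γ-positive. Aoki, Higashitani, Iyama, Kase and Mizuno proved that the h-polynomial of a τ-tilting finite algebra is unimodal, and asked whether it is γ-positive [AHIKM, §3]. We answer both questions.

### New results

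A *fan* in this paper is a finite complete fan of convex polyhedral cones. It need not be rational, simplicial, pointed or polytopal. Its smallest cone $o(\Sigma)$ is a linear subspace, and its *rank* $r$ is the codimension of $o(\Sigma)$. Every fan has a toric h-polynomial (§2), which is the usual h-polynomial in the simplicial case. Equation (1) then defines $\gamma(\Sigma)$.

Suppose $\Sigma'$ refines $\Sigma$. For $\tau\in\Sigma'$, let $\pi(\tau)$ be the smallest cone of $\Sigma$ containing $\tau$. The *excess* of $\tau$ is
$$\operatorname{ex}(\tau)=\dim\pi(\tau)-\dim\tau.$$

**Definition.** The refinement is *thin* if every cone has excess at most one. A *slicing* of $\Sigma$ is a fan obtained from $\Sigma$ by finitely many thin refinements. A fan is *sliceable* if it is a slicing of the trivial fan $\{\mathbb R^n\}$.

**Theorem A.** *Let $\Sigma$ be sliceable.*

1. *We have $\gamma(\Sigma)\ge0$.*
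2. *Let $\Sigma'$ be a slicing of $\Sigma$, and let $\Sigma''$ be the fan in the space $o(\Sigma)$ formed by the cones of $\Sigma'$ contained in it. Then*
$$\gamma(\Sigma')\ge\gamma(\Sigma)\,\gamma(\Sigma'')\ge\gamma(\Sigma).$$

**Theorem B.** *The following fans are sliceable, and hence γ-positive:*

1. *the fan of any real central hyperplane arrangement;*
2. *the g-fan of any τ-tilting finite algebra, over any field;*
3. *the quotient fan of any lattice congruence on the weak order of a finite Coxeter group;*
4. *the normal fan of any hypergraphic polytope with no triangular 2-face.*

The fourth class contains all flag nestohedra, among them the cube, the freehedron and the associahedron.

**Corollary C.** *Gal's conjecture holds for all simplicial arrangements and all τ-tilting finite algebras. Moreover:*

1. *Let $\mathcal A$ be a real central arrangement. Then $\gamma(\mathcal A)\ge\gamma(\mathcal A')$ for every subarrangement $\mathcal A'$. For every flat $X$, with localization $\mathcal A_X$ and restriction $\mathcal A^X$, we have $\gamma(\mathcal A)\ge\gamma(\mathcal A_X)\gamma(\mathcal A^X)$.*
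2. *Let $\Lambda$ be τ-tilting finite. Then $\gamma(\Lambda)\ge\gamma(\Lambda/I)$ for every ideal $I$. For every idempotent $e$ we have $\gamma(\Lambda)\ge\gamma(\Lambda/\Lambda e\Lambda)\gamma(e\Lambda e)$.*

For algebras, γ-positivity cannot be improved to real-rootedness (Proposition 4.3).

For τ-tilting finite $\Lambda$, the core label order of the lattice of torsion classes is the lattice of wide subcategories [En]. For a wide subcategory $\mathcal W$, let $D(\mathcal W)$ be the cone of stability conditions for which all objects of $\mathcal W$ are semistable.

**Theorem D.** *Chapoton's identity holds for a τ-tilting finite algebra if and only if every cone $D(\mathcal W)$ is simplicial modulo its lineality space. The identity, conjectured for nonkissing complexes in [GM], fails for every rectangular shape with at least $3\times3$ interior vertices.*

### Method

Deleting a hyperplane from a simplicial arrangement usually destroys simpliciality. We therefore run the induction through non-simplicial fans, and track one class for every cone. The formalism of §2 is Stanley's theory of subdivisions [St2], in the normalization of Kazhdan and Lusztig [KL].

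The main step is Proposition 3.2. It is an analogue for fans of the Kazhdan–Lusztig multiplication rule. It is also analogous to the matroid deletion formula of Braden and Vysogorets [BV], which was used in [FMSV] to prove that Z-polynomials of matroids are γ-positive. The only deep input to Theorem A is the nonnegativity of toric g-polynomials.

## 2. Toric polynomials and pushforward

Let $\Sigma$ be a fan in $\mathbb R^n$, and write $o=o(\Sigma)$. For cones $\tau\subseteq\sigma$ put $d(\tau,\sigma)=\dim\sigma-\dim\tau$.

The toric g-polynomials $g_{\tau\sigma}\in\mathbb Z[q]$ of [St1] are determined by three conditions: $g_{\tau\tau}=1$; $\deg g_{\tau\sigma}<d(\tau,\sigma)/2$ for $\tau\ne\sigma$; and

$$q^{d(\tau,\sigma)}g_{\tau\sigma}(q^{-1})=\sum_{\tau\subseteq\rho\subseteq\sigma}g_{\tau\rho}(q)\,(q-1)^{d(\rho,\sigma)}. \tag{2}$$

Thus $g_{\tau\sigma}$ depends only on the interval $[\tau,\sigma]$. This is the face lattice of the pointed cone $\sigma/\tau$, the image of $\sigma$ modulo $\operatorname{span}\tau$. So it is the face lattice of a convex polytope. We use the following theorem, due to Stanley [St1] for rational polytopes and to Karu [Ka1] in general.

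**Nonnegativity theorem.** *The toric g-polynomial of a convex polytope has nonnegative coefficients. In particular $g_{\tau\sigma}\ge0$.*

The toric h-polynomial of $\Sigma$ is
$$h(\Sigma;q)=\sum_{\sigma\in\Sigma}g_{o\sigma}(q)\,(q-1)^{n-\dim\sigma}.$$
It is monic of degree $r$ and depends only on the poset of cones.

Let $v$ be an indeterminate, and put
$$\varepsilon=v-v^{-1},\qquad \delta=v+v^{-1},\qquad G_{\tau\sigma}=v^{-d(\tau,\sigma)}g_{\tau\sigma}(v^2).$$
For $\tau\ne\sigma$ we have $G_{\tau\sigma}\in v^{-1}\mathbb N[v^{-1}]$. Let $m(\tau,\sigma)\ge0$ be the coefficient of $v^{-1}$ in $G_{\tau\sigma}$. Note that $m(\tau,\tau)=0$.

Let $K(\Sigma)$ be the free $\mathbb Z[v^{\pm1}]$-module with basis $(e_\sigma)_{\sigma\in\Sigma}$. Define a semilinear *bar map* and elements $C_\tau$ by
$$\bar v=v^{-1},\qquad \overline{e_\tau}=\sum_{\sigma\supseteq\tau}(-\varepsilon)^{d(\tau,\sigma)}e_\sigma,\qquad C_\tau=\sum_{\sigma\supseteq\tau}G_{\tau\sigma}e_\sigma.$$
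By triangularity, the $C_\tau$ form another basis. Put $K_{<0}=\bigoplus_\sigma v^{-1}\mathbb Z[v^{-1}]e_\sigma$.

**Lemma 2.1.** *Each $C_\tau$ is bar-invariant. The only bar-invariant element of $K_{<0}$ is zero.*

*Proof.* Put $q=v^2$ in (2) and divide by $v^{d(\tau,\sigma)}$. This gives $\overline{G_{\tau\sigma}}=\sum_\rho G_{\tau\rho}\,\varepsilon^{d(\rho,\sigma)}$. Replacing $v$ by $v^{-1}$, we get
$$G_{\tau\sigma}=\sum_{\tau\subseteq\rho\subseteq\sigma}\overline{G_{\tau\rho}}\,(-\varepsilon)^{d(\rho,\sigma)},$$
which says that $\overline{C_\tau}=C_\tau$.

Given a nonzero bar-invariant element, choose a minimal cone in its support. The coefficient of that cone is invariant under $v\mapsto v^{-1}$. It therefore does not lie in $v^{-1}\mathbb Z[v^{-1}]$. ∎

Now let $\Sigma'$ be any refinement of $\Sigma$. Write $\sigma^\circ$ for the relative interior of $\sigma$. Then $\tau^\circ\subseteq\pi(\tau)^\circ$ for all $\tau\in\Sigma'$. Define a $\mathbb Z[v^{\pm1}]$-linear map
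$$\pi_*:K(\Sigma')\to K(\Sigma),\qquad \pi_*e_\tau=\varepsilon^{\operatorname{ex}(\tau)}e_{\pi(\tau)}.$$
These maps are compatible with composition of refinements.

We will use the following decomposition twice. Fix $\tau\in\Sigma'$ and $\rho\in\Sigma$ with $\rho\supseteq\pi(\tau)$. Choose $x\in\tau^\circ$, and an open cube $\Omega$ around $x$ that meets only those cones of $\Sigma'$ which contain $x$. Then

$$\Omega\cap\rho^\circ=\bigsqcup_{\rho'\supseteq\tau,\ \pi(\rho')=\rho}\Omega\cap(\rho')^\circ. \tag{3}$$

All the sets in (3) are nonempty, convex and relatively open.

**Lemma 2.2.** *The map $\pi_*$ commutes with the bar map.*

*Proof.* Taking compactly supported Euler characteristics in (3) gives
$$\sum_{\rho'\supseteq\tau,\ \pi(\rho')=\rho}(-1)^{\operatorname{ex}(\rho')}=1.$$
Therefore
$$\pi_*\overline{e_\tau}=\sum_{\rho'\supseteq\tau}(-\varepsilon)^{d(\tau,\rho')}\varepsilon^{\operatorname{ex}(\rho')}e_{\pi(\rho')}=\sum_{\rho\supseteq\pi(\tau)}(-\varepsilon)^{\dim\rho-\dim\tau}e_\rho.$$
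The last sum equals $(-\varepsilon)^{\operatorname{ex}(\tau)}\,\overline{e_{\pi(\tau)}}=\overline{\pi_*e_\tau}$. ∎

The module of the trivial fan is $\mathbb Z[v^{\pm1}]$. The pushforward of $C_o$ to it is
$$Z(\Sigma):=\sum_\sigma G_{o\sigma}\,\varepsilon^{n-\dim\sigma}=v^{-r}h(\Sigma;v^2).$$
By the two lemmas, $Z(\Sigma)$ is bar-invariant. Hence $h(\Sigma)$ is palindromic, and (1) becomes

$$Z(\Sigma)=\sum_i\gamma_i(\Sigma)\,\delta^{r-2i}. \tag{4}$$

## 3. Thin refinements

Throughout Lemma 3.1 and Proposition 3.2, $\Sigma'$ is a thin refinement of $\Sigma$. Fix $\tau\in\Sigma'$ and put $\sigma=\pi(\tau)$.

**Lemma 3.1.** *Suppose $\operatorname{ex}(\tau)=1$. For every $\rho\supseteq\sigma$ in $\Sigma$ there is a cone $\rho'\supseteq\tau$ in $\Sigma'$ such that $\pi(\rho')=\rho$, $\operatorname{ex}(\rho')=1$, and $\rho'/\tau$ is linearly isomorphic to $\rho/\sigma$.*

*Proof.* Take $x$ and $\Omega$ as in (3). Suppose that all cones $\rho'$ in (3) have excess zero. Then the pieces in (3) are open in the connected set $\Omega\cap\rho^\circ$, so there is only one piece. Its cone $\rho'$ is closed, so it contains $\Omega\cap\rho$, and hence $\Omega\cap\sigma$.

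The point $x$ lies in the relative interior of the convex set $\Omega\cap\sigma$, and also in the face $\tau$ of $\rho'$. So $\tau$ contains $\Omega\cap\sigma$. This contradicts $\dim\tau<\dim\sigma$.

Thus some $\rho'$ in (3) has excess one. Let $L=\operatorname{span}\rho'$, a hyperplane in $\operatorname{span}\rho$. Every proper face of $\rho'$ has dimension at most $\dim\rho-2$. By thinness, it lies in the boundary of $\rho$. Hence $(\rho')^\circ=\rho'\cap\rho^\circ$. This set is nonempty, open and closed in the convex set $L\cap\rho^\circ$, so it equals $L\cap\rho^\circ$. Taking closures gives
$$\rho'=L\cap\rho.$$

Now $L\cap\sigma$ is a face of $\rho'$ with $x$ in its relative interior. So $L\cap\sigma=\tau$ and $L\cap\operatorname{span}\sigma=\operatorname{span}\tau$. In particular $\sigma\not\subseteq L$, so $L+\operatorname{span}\sigma=\operatorname{span}\rho$. The natural map
$$L/\operatorname{span}\tau\longrightarrow\operatorname{span}\rho/\operatorname{span}\sigma$$
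is therefore an isomorphism. It sends $\rho'/\tau$ into $\rho/\sigma$.

To see that the image is all of $\rho/\sigma$, let $p\in\rho$. Choose $s\in\operatorname{span}\sigma$ with $p+s\in L$. After adding a large multiple of $x\in L\cap\sigma^\circ$ to $s$, we may assume $s\in\sigma$. Then $p+s\in L\cap\rho=\rho'$. ∎

**Proposition 3.2.** *For $\rho\supseteq\sigma$ in $\Sigma$ put*
$$w(\rho)=\sum_{\rho'\supseteq\tau,\ \pi(\rho')=\rho,\ \operatorname{ex}(\rho')=1}m(\tau,\rho').$$
*Then*
$$\pi_*C_\tau=\begin{cases}\displaystyle C_\sigma+\sum_{\rho\supseteq\sigma}w(\rho)\,C_\rho&\text{if }\operatorname{ex}(\tau)=0,\\[3mm] \displaystyle \delta\,C_\sigma+\sum_{\rho\supseteq\sigma}\bigl(w(\rho)-m(\sigma,\rho)\bigr)C_\rho&\text{if }\operatorname{ex}(\tau)=1.\end{cases}$$
*In both cases, the coefficients in the sum are nonnegative integers.*

*Proof.* Both sides are bar-invariant by Lemmas 2.1 and 2.2. By Lemma 2.1 it suffices to show that they agree modulo $K_{<0}$.

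Let $\rho'\supsetneq\tau$. Its contribution to $\pi_*C_\tau$ is $G_{\tau\rho'}\,\varepsilon^{\operatorname{ex}(\rho')}e_{\pi(\rho')}$. If $\operatorname{ex}(\rho')=0$, this lies in $K_{<0}$. If $\operatorname{ex}(\rho')=1$, it is congruent to $m(\tau,\rho')e_{\pi(\rho')}$. By thinness there are no other cases, so
$$\pi_*C_\tau\equiv v^{\operatorname{ex}(\tau)}e_\sigma+\sum_\rho w(\rho)e_\rho.$$
On the other hand,
$$C_\rho\equiv e_\rho,\qquad \delta C_\sigma\equiv v\,e_\sigma+\sum_\rho m(\sigma,\rho)e_\rho.$$
Both formulas follow.

The nonnegativity theorem shows that every summand of $w(\rho)$ is nonnegative. If $\operatorname{ex}(\tau)=1$, Lemma 3.1 shows that one of the summands equals $m(\sigma,\rho)$. Hence $w(\rho)\ge m(\sigma,\rho)$ in that case. ∎

**Proof of Theorem A.** Put $K^+(\Sigma)=\bigoplus_\sigma\mathbb N[\delta]\,C_\sigma$. By Proposition 3.2, pushforward along a thin refinement preserves $K^+$. Hence so does pushforward along any slicing.

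For the trivial fan, $K^+=\mathbb N[\delta]$. If $\Sigma$ is sliceable, it follows that $Z(\Sigma)\in\mathbb N[\delta]$. By (4), this proves part 1.

For part 2, write $o'=o(\Sigma')$ and

$$\pi_*C_{o'}=\sum_{\rho\in\Sigma}c_\rho C_\rho,\qquad c_\rho\in\mathbb N[\delta]. \tag{5}$$

Among the $C_\rho$, only $C_o$ involves $e_o$. Comparing coefficients of $e_o$ gives
$$c_o=\sum_{\tau\in\Sigma''}G_{o'\tau}\,\varepsilon^{\dim o-\dim\tau}=Z(\Sigma'').$$
So $\gamma(\Sigma'')\ge0$, and its constant term is $1$. Pushing (5) forward to the trivial fan gives
$$Z(\Sigma')-Z(\Sigma'')Z(\Sigma)\in\mathbb N[\delta].$$
The ranks of $\Sigma$ and $\Sigma''$ add up to the rank of $\Sigma'$. Part 2 now follows from (4). ∎

**Example.** Cut the coordinate fan of $\mathbb R^4$ by the hyperplane $x_1+x_2+x_3+x_4=0$, and apply Proposition 3.2 to $\tau=\{0\}$. The cones with $w(\rho)\neq0$ are the twelve two-dimensional cones that are split, and the six orthants whose section is a cone over a quadrilateral. Each has $w(\rho)=1$. So $Z=\delta^4+12\delta^2+6$, and the toric h-vector is $(1,16,36,16,1)$.

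## 4. Sliceable fans

For a polytope $P$ and a linear functional $\theta$, let $P^\theta$ be the face on which $\theta$ is maximal. Its *direction space* is the span of the differences of its points. Recall that $(P+Q)^\theta=P^\theta+Q^\theta$.

**Lemma 4.1.** *If $\dim(P+Q)^\theta\le\dim P^\theta+1$ for all $\theta$, then the normal fan of $P+Q$ is a thin refinement of the normal fan of $P$.*

*Proof.* It is always a refinement. The normal cone of $P$ that has $\theta$ in its relative interior has codimension $\dim P^\theta$, and likewise for $P+Q$. ∎

### 4.1 Hyperplane arrangements

The fan of an arrangement is the normal fan of a Minkowski sum of segments, one for each hyperplane. Adding a segment satisfies the hypothesis of Lemma 4.1. So the fan of $\mathcal A$ is a slicing of the fan of any subarrangement, including the empty one. This proves Theorem B(1).

Corollary C(1) follows from Theorem A(2). For the product inequality, note that the smallest cone in the fan of $\mathcal A_X$ is $X$, and that the cones of $\mathcal A$ inside $X$ form the fan of $\mathcal A^X$. ∎

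### 4.2 τ-tilting finite algebras

Let $\Lambda$ be a finite-dimensional algebra with $n$ simple modules. Identify $\mathbb R^n$ with $K_0(\operatorname{proj}\Lambda)_{\mathbb R}$, the space of linear functionals on $K_0(\operatorname{mod}\Lambda)_{\mathbb R}$.

A *brick* is a module whose endomorphism ring is a division ring. A *semibrick* is a set of pairwise Hom-orthogonal bricks. A subcategory is *wide* if it is closed under kernels, cokernels and extensions. Taking simple objects is a bijection from wide subcategories to semibricks.

For $\theta\in\mathbb R^n$, define a torsion class and a torsion-free class by
$$\overline{\mathcal T}_\theta=\{X:\theta(X/Y)\ge0\text{ for all }Y\subseteq X\},\qquad \overline{\mathcal F}_\theta=\{X:\theta(Y)\le0\text{ for all }Y\subseteq X\}.$$
Their intersection $\mathcal W_\theta$ is the wide subcategory of *θ-semistable* modules. Its simple objects are the *θ-stable* modules, which are bricks.

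Assume from now on that $\Lambda$ is τ-tilting finite. We use three known facts.

- **(F1)** An algebra is τ-tilting finite if and only if it has finitely many bricks up to isomorphism [DIJ].
- **(F2)** The g-fan $\Sigma(\Lambda)$ is a complete simplicial fan. It has one cone of dimension $|X|+|P|$ for each basic τ-rigid pair $(X,P)$, where $|\cdot|$ counts indecomposable summands. Two functionals lie in the relative interior of the same cone if and only if they have the same pair $(\overline{\mathcal T}_\theta,\overline{\mathcal F}_\theta)$ [DIJ, As].
- **(F3)** The coefficient of $q^j$ in $h(\Sigma(\Lambda))$ is the number of semibricks with $j$ elements [AHIKM, Theorem 1.1].

Following [BKT, Fe], the *Newton polytope* $N(X)$ of a module $X$ is the convex hull of the classes of its submodules. Call a set $\mathcal B$ of isomorphism classes of bricks *closed* if it contains every brick that is a subquotient of one of its members. Put $P_{\mathcal B}=\sum_{B\in\mathcal B}N(B)$.

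**Lemma 4.2.** *If $\mathcal B$ is closed, the direction space of $P_{\mathcal B}^\theta$ is spanned by the classes of the θ-stable members of $\mathcal B$. If $\mathcal B$ consists of all bricks, the normal fan of $P_{\mathcal B}$ is $\Sigma(\Lambda)$.*

The second assertion is essentially in [Fe, AHIKM]. We include its short proof.

*Proof.* Call a submodule of $B$ *optimal* if it maximizes $\theta$. Then $N(B)^\theta$ is the convex hull of the classes of optimal submodules. Since
$$\theta(Y+Y')+\theta(Y\cap Y')=\theta(Y)+\theta(Y'),$$
optimal submodules are closed under sum and intersection.

Each optimal submodule is therefore joined to the smallest one by a saturated chain of optimal submodules. The successive quotients of such a chain are θ-stable. So the direction space of $N(B)^\theta$ is spanned by classes of θ-stable subquotients of $B$, and these belong to $\mathcal B$. If $B$ is itself θ-stable, then $N(B)^\theta$ is the segment from $0$ to $[B]$. This proves the first assertion.

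A submodule $Y\subseteq B$ is optimal if and only if $Y\in\overline{\mathcal T}_\theta$ and $B/Y\in\overline{\mathcal F}_\theta$. Necessity is clear. Sufficiency follows from
$$\theta(Y')=\theta(Y'\cap Y)+\theta\bigl((Y'+Y)/Y\bigr)\le\theta(Y).$$
So the pair $(\overline{\mathcal T}_\theta,\overline{\mathcal F}_\theta)$ determines all the faces $N(B)^\theta$.

Conversely, $B\in\overline{\mathcal T}_\theta$ if and only if $[B]\in N(B)^\theta$, and $B\in\overline{\mathcal F}_\theta$ if and only if $0\in N(B)^\theta$. Torsion classes and torsion-free classes are determined by the bricks they contain [DIRRT]. So the faces $N(B)^\theta$, taken over all bricks, determine the pair. The second assertion now follows from (F2). ∎

**Proof of Theorem B(2) and Corollary C(2).** Let $\mathcal B$ be closed, and let $B$ be a brick of minimal length outside $\mathcal B$. Then $\mathcal B\cup\{B\}$ is closed. By Lemma 4.2, passing from $\mathcal B$ to $\mathcal B\cup\{B\}$ adds at most the one generator $[B]$ to each direction space. By Lemma 4.1, this refinement of normal fans is thin.

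By (F1), we reach the set of all bricks after finitely many steps. So $\Sigma(\Lambda)$ is a slicing of the normal fan of $P_{\mathcal B}$ for every closed $\mathcal B$. The case $\mathcal B=\emptyset$ proves Theorem B(2).

The bricks of $\Lambda/I$ form a closed set. The corresponding normal fan is the preimage of $\Sigma(\Lambda/I)$ under restriction of functionals. It is therefore sliceable, and its γ-polynomial is $\gamma(\Lambda/I)$. For $I=\Lambda e\Lambda$, its smallest cone is $K_0(\operatorname{proj}e\Lambda e)_{\mathbb R}$. The cones of $\Sigma(\Lambda)$ in this subspace form $\Sigma(e\Lambda e)$ [AHIKM, Theorem 1.5]. Theorem A(2) gives both inequalities. ∎

**Proposition 4.3.** *There is a representation-finite algebra with eight simple modules whose h-polynomial is not real-rooted.*

*Proof.* Take the quiver with arrows $i'\to i\to0$ for $i=1,2,3$, together with $0\to0'$. Set all paths of length two equal to zero.

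By the separated quiver construction, the indecomposable representations are:

- those of the $D_4$ subquiver on $\{0,1,2,3\}$;
- the four simples $S_{j'}$;
- four modules $E_j$ of length two, supported on $\{j,j'\}$.

Modules with disjoint supports are Hom-orthogonal. The module $E_j$ is not orthogonal to $S_{j'}$. Nor is it orthogonal to a $D_4$-representation $X$ with $X_j\ne0$: there is a nonzero map $X\to S_j\to E_j$ if $j\neq0$, and a nonzero map $E_0\to S_0\to X$ if $j=0$.

Sort the semibricks by the set $J$ of indices $j$ for which they contain $E_j$. By (F3),
$$h(q)=\sum_{J\subseteq\{0,1,2,3\}}q^{|J|}(1+q)^{4-|J|}\,h(D_4\setminus J;q).$$
Hence $\gamma=\sum_Jz^{|J|}\gamma(D_4\setminus J)$. The Narayana polynomials of types $A_1,A_2,A_3,D_4$ have γ-polynomials $1$, $1+z$, $1+3z$ and $1+8z+2z^2$. Therefore
$$\gamma=(1+8z+2z^2)+z(4+9z)+z^2(6+3z)+4z^3+z^4=(1+z)(1+11z+6z^2+z^3).$$
With $u=z+2$, the cubic factor is $u^3-u-5$, which has negative discriminant. So $\gamma$ has a non-real root. Hence so does $h(q)=(1+q)^8\gamma\bigl(q/(1+q)^2\bigr)$. ∎

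### 4.3 Quotients of the weak order

Let $\Theta$ be a lattice congruence on the weak order of a finite Coxeter group. The unions of the chambers in the Θ-classes are the maximal cones of a fan $\Sigma_\Theta$ [Re].

The weak order is congruence uniform [CLM]. In particular, distinct join-irreducible elements $j$ give distinct congruences $\operatorname{con}(j_*,j)$. Here $j_*$ is the unique element covered by $j$, and $\operatorname{con}(a,b)$ is the smallest congruence identifying $a$ with $b$.

**Proof of Theorem B(3).** The coarsest congruence gives the trivial fan. So it suffices to show that $\Sigma_{\Theta'}$ is a thin refinement of $\Sigma_\Theta$ whenever $\Theta$ covers $\Theta'$. The congruence lattice is distributive, so exactly one join-irreducible congruence lies below $\Theta$ and not below $\Theta'$.

Let $a\lessdot b$ be contracted by $\Theta$ and not by $\Theta'$. Congruences generated by covers are join-irreducible, so $\operatorname{con}(a,b)$ is that unique congruence. Choose $j$ minimal with $j\le b$ and $j\not\le a$. Then $j$ is join-irreducible, $j\wedge a=j_*$ and $j\vee a=b$. Hence $\operatorname{con}(j_*,j)=\operatorname{con}(a,b)$, and $j$ does not depend on the chosen cover.

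The unique inversion of $j$ that is not an inversion of $j_*$ is an inversion of $b$ and not of $a$. Thus all such covers cross the same hyperplane $H$.

Let $\rho$ be a maximal cone of $\Sigma_\Theta$. By convexity, two chambers of $\rho$ on the same side of $H$ are joined by a gallery in $\rho$ that does not cross $H$. They are therefore Θ′-equivalent. So in $\Sigma_{\Theta'}$ the cone $\rho$ is either unchanged or cut in two by $H$. Cutting a cone by one hyperplane produces only faces of excess at most one. ∎

### 4.4 Hypergraphic polytopes

A *hypergraphic polytope* is a sum $P=\sum_{S\in\mathcal H}\Delta_S$. Here $\mathcal H$ is a set of nonempty subsets of $\{1,\dots,n\}$, and $\Delta_S$ is the convex hull of the standard basis vectors indexed by $S$.

**Proof of Theorem B(4).** Add the simplices in order of weakly increasing size. Suppose that the hypothesis of Lemma 4.1 fails at $\theta$ when $\Delta_S$ is added. For $T\in\mathcal H$, let $M_T$ be the set of $i\in T$ at which $\theta_i$ is maximal.

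Form the graph in which $M_T$ is a clique for each $T$ preceding $S$. Since the dimension of the face rises by at least two, $M_S$ meets at least three components of this graph. Choose $i,j,k\in M_S$ in different components.

Now choose $\theta'$ with the following properties:

- its coordinates outside $S$ exceed those in $S$;
- on $S$ it preserves all strict inequalities between coordinates of $\theta$;
- its maximum on $S$ is $\theta'_i=\theta'_j=\theta'_k$, and it has no other ties.

If $T\not\subseteq S$, then $\Delta_T^{\theta'}$ is a point. If $T\subsetneq S$, then $T$ precedes $S$. The maximizers of $\theta'$ on $T$ lie in $M_T$, which contains at most one of $i,j,k$. So $\Delta_T^{\theta'}$ is again a point. Hence $P^{\theta'}$ is a translate of the triangle $\Delta_{\{i,j,k\}}$, a contradiction. ∎

## 5. Chapoton's identity

Let $\Lambda$ be τ-tilting finite with $n$ simple modules. For a wide subcategory $\mathcal W$, let $\operatorname{rk}\mathcal W$ be its number of simple objects. Let $\operatorname{supp}\mathcal W$ be the set of simple Λ-modules that occur as composition factors of its objects.

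Let $\mu$ be the Möbius function of the lattice of wide subcategories. Define
$$F(x,y)=\sum_{(X,P)}x^{|X|}y^{|P|},\qquad M(x,y)=\sum_{\mathcal U\subseteq\mathcal V}\mu(\mathcal U,\mathcal V)\,x^{\operatorname{rk}\mathcal U}y^{\operatorname{rk}\mathcal V},$$
where the first sum is over basic τ-rigid pairs. In the form used in [Mü], *Chapoton's identity* is

$$F(x,y)=y^nM\Bigl(\frac{y+1}{y-x},\frac{y-x}{y}\Bigr). \tag{6}$$

For cluster complexes of finite type, it was conjectured by Chapoton [Ch] and proved by Athanasiadis [At].

We need one more known fact.

- **(F4)** Every wide subcategory equals $\mathcal W_\theta$ for some $\theta$. If $\theta\in\sigma^\circ$ with $\sigma\in\Sigma(\Lambda)$, then $\operatorname{rk}\mathcal W_\theta=n-\dim\sigma$ [Ja, Yu, BST].

Put $D(\mathcal W)=\{\theta:\mathcal W\subseteq\mathcal W_\theta\}$. These polyhedral cones are the shard intersections of [Mi]. By (F4), $D(\mathcal W)\subseteq D(\mathcal U)$ if and only if $\mathcal U\subseteq\mathcal W$.

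Moreover, $\dim D(\mathcal W)=n-\operatorname{rk}\mathcal W$. To see this, write $\mathcal W=\mathcal W_\theta$ with $\theta\in\sigma^\circ$. Then $D(\mathcal W)$ contains $\sigma$ by (F2). It also annihilates the classes of the θ-stable modules, which span a space of dimension $n-\dim\sigma$ by Lemma 4.2.

**Lemma 5.1.** *Let $\theta\in D(\mathcal U)$, and let $\mathcal W$ be the Serre subcategory of $\mathcal W_\theta$ generated by $\mathcal U$. Then $D(\mathcal W)$ is the smallest face of $D(\mathcal U)$ containing $\theta$.*

*Proof.* The cone $D(\mathcal U)$ is defined by $\eta(B)=0$ and $\eta(Y)\le0$, where $B$ runs over the simple objects of $\mathcal U$ and $Y$ over their submodules. The smallest face containing $\theta$ is obtained by imposing $\eta(Y)=0$ whenever $\theta(Y)=0$. These $Y$ are exactly the subobjects of the modules $B$ in the abelian category $\mathcal W_\theta$.

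If $\eta$ lies on this face, all these $Y$ are η-semistable. Hence so are the composition factors of each $B$ in $\mathcal W_\theta$, and therefore $\mathcal W\subseteq\mathcal W_\eta$. Conversely, let $\eta\in D(\mathcal W)$. Then $\eta\in D(\mathcal U)$. All these $Y$ lie in $\mathcal W$, so $\eta(Y)=0$. ∎

In particular, every face of $D(\mathcal U)$ has the form $D(\mathcal W)$. Taking $\theta=0$ shows that, modulo its lineality space, $D(\mathcal W)$ has dimension
$$d(\mathcal W)=|\operatorname{supp}\mathcal W|-\operatorname{rk}\mathcal W.$$
Define
$$\varphi_{\mathcal W}(s)=\sum_{\text{faces }G\text{ of }D(\mathcal W)}s^{\dim D(\mathcal W)-\dim G},\qquad T(a,b,c)=\sum_{\mathcal W}a^{\operatorname{rk}\mathcal W}\,b^{d(\mathcal W)}\,c^{\,n-|\operatorname{supp}\mathcal W|}.$$

**Proposition 5.2.** *For every τ-tilting finite algebra,*
$$M(x,y)=\sum_{\mathcal W}(xy-y)^{\operatorname{rk}\mathcal W}\varphi_{\mathcal W}(-y),\qquad F(x,y)=T(1+x,x,y).$$

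*Proof.* Define two elements of the incidence algebra. Let $\Phi(\mathcal U,\mathcal W)=1$ if $D(\mathcal W)$ is a face of $D(\mathcal U)$. Let $\Psi(\mathcal W,\mathcal V)=1$ if $\mathcal W$ is a Serre subcategory of $\mathcal V$. All other values are zero.

We claim that $\Phi\Psi$ is the zeta function. Let $\mathcal U\subseteq\mathcal V=\mathcal W_\theta$. Lemma 5.1 provides one $\mathcal W$ with $\Phi(\mathcal U,\mathcal W)=\Psi(\mathcal W,\mathcal V)=1$. Any other such $\mathcal W'$ is a Serre subcategory of $\mathcal V$ containing $\mathcal U$, so it contains $\mathcal W$. Then $D(\mathcal W')\subseteq D(\mathcal W)$ is a face of $D(\mathcal U)$ containing $\theta$. By minimality, $\mathcal W'=\mathcal W$. This proves the claim.

Face lattices are Eulerian, and the Serre subcategories of $\mathcal V$ form a Boolean lattice of rank $\operatorname{rk}\mathcal V$. So each of $\Phi$ and $\Psi$ is inverted by multiplying its values by $(-1)^{\text{rank difference}}$. Substituting $\mu=\Psi^{-1}\Phi^{-1}$ gives
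$$M(x,y)=\sum_{\mathcal W}\Bigl(\sum_{\mathcal U}\Psi^{-1}(\mathcal U,\mathcal W)x^{\operatorname{rk}\mathcal U}\Bigr)\Bigl(\sum_{\mathcal V}\Phi^{-1}(\mathcal W,\mathcal V)y^{\operatorname{rk}\mathcal V}\Bigr).$$
The first factor is $(x-1)^{\operatorname{rk}\mathcal W}$, and the second is $y^{\operatorname{rk}\mathcal W}\varphi_{\mathcal W}(-y)$. This proves the formula for $M$.

For a set $J$ of simple modules, let $\Lambda_J$ be the idempotent quotient of $\Lambda$ whose modules are those supported on $J$. By (F3), its homogenized h-polynomial is
$$h_J(a,b)=\sum_{\operatorname{supp}\mathcal W\subseteq J}a^{\operatorname{rk}\mathcal W}\,b^{|J|-\operatorname{rk}\mathcal W}.$$
The binomial theorem gives

$$T(a,b,c)=\sum_J(c-b)^{n-|J|}\,h_J(a,b). \tag{7}$$

The τ-rigid pairs of $\Lambda_J$ correspond to the pairs $(X,P)$ of $\Lambda$ in which $P$ contains the projective covers of all simples outside $J$ [AIR, Lemma 2.1]. Writing $y=x+(y-x)$, we obtain
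$$F(x,y)=\sum_J(y-x)^{n-|J|}\sum_{\sigma\in\Sigma(\Lambda_J)}x^{\dim\sigma}=\sum_J(y-x)^{n-|J|}\,h_J(1+x,x).$$
By (7), this equals $T(1+x,x,y)$. ∎

**Proof of Theorem D.** The polynomial $T$ is homogeneous of degree $n$. By the formula for $F$, identity (6) is therefore equivalent to

$$M(x,y)=T(xy-y,\,1-y,\,1). \tag{8}$$

Put $a=xy-y$ and $s=-y$. These are algebraically independent. The difference of the two sides of (8) is
$$\sum_{\mathcal W}a^{\operatorname{rk}\mathcal W}\Bigl(\varphi_{\mathcal W}(s)-(1+s)^{d(\mathcal W)}\Bigr).$$
It vanishes if every $D(\mathcal W)$ is simplicial modulo its lineality space.

Conversely, its coefficient of $s$ is
$$\sum_{\mathcal W}a^{\operatorname{rk}\mathcal W}\bigl(\#\{\text{facets of }D(\mathcal W)\}-d(\mathcal W)\bigr).$$
A pointed cone of dimension $d$ has at least $d$ facets, with equality only if it is simplicial. So there is no cancellation, and the criterion follows.

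Garver and McConville [GM] state the identity in a different form. In our notation it reads
$$M(-y/x,-x)=(1-y)^nF\Bigl(\frac{x+y}{1-y},\frac{y}{1-y}\Bigr).$$
The right side is $T(1+x,x+y,y)$. Since each $h_J$ is symmetric, (7) shows that this equals $T(x+y,1+x,1)$. So their form is also equivalent to (8).

To a grid shape, [PPP] attaches a representation-finite gentle algebra. Its simple modules are indexed by the interior vertices, and straight segments give uniserial modules. Its g-fan realizes the reduced nonkissing complex, and its lattice of torsion classes is the Grid-Tamari order. Under this correspondence and [En], the triangles of [GM] are those defined above. Orientation conventions do not matter, because $M$ and $T$ are unchanged on passing to the opposite algebra.

Suppose that an interior vertex $c$ has four interior neighbours. The horizontal and vertical three-vertex segments centred at $c$ give two uniserial modules. From top to socle, their composition factors are $a_1,c,b_1$ and $a_2,c,b_2$, where the five vertices are distinct. The only common factor is neither a top nor a socle, so the two modules form a semibrick.

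Let $\mathcal W$ be the corresponding wide subcategory. Then $D(\mathcal W)$ is defined by
$$\theta_{a_i}+\theta_c+\theta_{b_i}=0,\qquad \theta_{b_i}\le0,\qquad \theta_{b_i}+\theta_c\le0\qquad(i=1,2).$$
Modulo its lineality space, this is a three-dimensional cone with coordinates $(\theta_{b_1},\theta_{b_2},\theta_c)$. It has four extreme rays, spanned by
$$(-1,0,0),\quad(0,-1,0),\quad(0,0,-1),\quad(-1,-1,1).$$
So it is not simplicial, and the identity fails. Every rectangle with at least $3\times3$ interior vertices has such a vertex $c$. ∎

## 6. What remains open

We do not prove Gal's conjecture for arbitrary flag spheres. Our proof uses convexity, both in Lemma 3.1 and through the nonnegativity theorem. It therefore does not cover non-realizable simplicial oriented matroids, or abstract congruence-uniform lattices with regular diagrams.
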